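\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumerate,fullpage,hyperref}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{Question*}{Question}
\newtheorem*{Claim*}{Claim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Norm}{Norm}
\newcommand{\fa}{\mathfrak a}
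\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\title{Asymptotically Sharp Containments of Symbolic Powers in Normal Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that singularities do not affect the leading coefficient in the comparison theorem for symbolic powers. Namely, let $R$ be a normal domain essentially of finite type over an excellent local ring, in any characteristic, and let $\ve>0$. Then there is a constant $C$ such that $I^{(m)}\subseteq I^{(n_1)}\cdots I^{(n_k)}$ for every ideal $I$ whenever $m\geq(1+\ve)(n_1+\dots+n_k)+Ck$. We prove the same containments for the valuation ideals of Rees valuations on an excellent normal local domain. It follows that a single symbolic power, with exponent independent of the ideal, computes every Waldschmidt constant to any prescribed relative accuracy.
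\end{abstract}

\maketitle

\section{Introduction}

Ein, Lazarsfeld, and Smith discovered in \cite{ELS1} that symbolic powers on a smooth complex variety obey containments which do not depend on the ideal. After work of Hochster--Huneke, Johnson, Ma--Schwede, and Murayama \cite{HH02,J,MS,Mu}, their theorem takes the following form. If $R$ is regular of dimension $d\geq1$, then for every ideal $I$ and all positive integers $n_1,\dots,n_k$,
\begin{equation}
I^{(m)}\subseteq I^{(n_1)}\cdots I^{(n_k)}\quad\text{whenever}\quad m\geq n_1+\dots+n_k+(d-1)k. \tag{$\star$}\label{star}
\end{equation}
Here $I^{(n)}=I^nR_W\cap R$, where $W$ is the complement of the union of the associated primes of $I$. When every $n_i$ is $1$, this reads $I^{(dk)}\subseteq I^k$. When the $n_i$ are large it says much more: the obvious containment $I^{(n_1)}\cdots I^{(n_k)}\subseteq I^{(n_1+\dots+n_k)}$ can be reversed at a negligible cost. So the symbolic Rees algebra, which is often not Noetherian, is approximated by the subalgebra generated in one large degree, uniformly in $I$.

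Work on singular rings has concentrated on the \emph{uniform symbolic topology property}, that is, the existence of some $h$ with $I^{(hk)}\subseteq I^k$ for all (prime) ideals $I$ and all $k$. Huneke, Katz, and Validashti proved it for a large class of isolated singularities and asked about complete local domains in general \cite{HKV}. It holds for diagonally $F$-regular rings \cite{CS}, among them many Hibi rings \cite{PST}, for determinantal rings \cite{Sm}, and for $F$-finite strongly $F$-regular rings \cite{Po}. Luo and Polstra recently treated klt singularities and bounded $h$ in terms of the $F$-signature \cite{LP}. By itself, such a bound gives the containment in \eqref{star} only for $m\geq h(n_1+\dots+n_k)$, and $h$ grows with the singularities.

The coefficient $1$ in \eqref{star} comes from subadditivity of multiplier or test ideals, which on a singular ring holds only up to a Jacobian factor \cite{HH02,Ta}. Diagonal $F$-regularity was designed to remove that factor. However, Page, Smolkin, and Tucker showed that it already fails for a five-dimensional Hibi ring with terminal singularities \cite{PST}. This leaves the following problem.

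\begin{Question*}
How much of the leading coefficient in \eqref{star} survives on a singular ring?
\end{Question*}

Our main result is that essentially all of it does.

\begin{theorema}[\textit{cf.} Theorem \ref{thm:symbolic}]
Let $R$ be a normal domain essentially of finite type over an excellent local ring, and let $\ve>0$. There is a constant $C=C(R,\ve)$ such that, for every ideal $I$ and all positive integers $n_1,\dots,n_k$,
\[
I^{(m)}\subseteq I^{(n_1)}\cdots I^{(n_k)}\quad\text{whenever}\quad m\geq(1+\ve)(n_1+\dots+n_k)+Ck.
\]
\end{theorema}

\noindent
This covers all normal affine varieties, in particular all Hibi rings, and all complete normal local domains, including those of mixed characteristic. The case $n_i=1$ is the uniform symbolic topology property, in which $\ve$ plays no role. The point of the theorem is that the singularities affect only the term $Ck$, as they must (Example \ref{ex:An}). The coefficient $1+\ve$ cannot be lowered below $1$, even for principal ideals. We do not know whether $\ve=0$ is allowed, and our constant $C$ is not effective.

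Theorem A is deduced from a statement about valuation ideals. Call a finite set $\Sigma$ of valuations \emph{admissible} if each $w\in\Sigma$ is a Rees valuation of some ideal $I_w$, scaled so that $w(I_w)\leq1$. Put
\[
\fa_n(\Sigma)=\{f\in R\mid w(f)\geq n\text{ for all }w\in\Sigma\}.
\]

\begin{theoremb}[\textit{cf.} Theorem \ref{thm:valuation}]
Let $R$ be an excellent normal local domain and $\ve>0$. There is a constant $C$ such that $\fa_m(\Sigma)\subseteq\fa_{n_1}(\Sigma)\cdots\fa_{n_k}(\Sigma)$ for every admissible $\Sigma$ whenever $m\geq(1+\ve)(n_1+\dots+n_k)+Ck$.
\end{theoremb}

At regular points, approximation theorems for valuation ideals are due to Ein--Lazarsfeld--Smith and Datta \cite{ELS2,Da}. At singular points, the statement for one fixed $\Sigma$ is a local counterpart of the envelope conjecture of Boucksom and Jonsson \cite{BJ}. That conjecture was recently proved by Wu in equal characteristic zero \cite{Wu}, and by Fang, Han, and Xia over algebraically closed trivially valued fields \cite{FHX}. Those results concern one envelope at a time, and we do not use them. What Theorem A requires is one constant for all $\Sigma$.

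For a semivaluation $v\geq0$ on $R$, let $\widehat v(I)=\lim_n v(I^{(n)})/n$. If $R$ is graded and $v$ is the initial degree, this is the Waldschmidt constant.

\begin{theoremc}[\textit{cf.} Corollary \ref{cor:wald}]
Let $R$ and $\ve$ be as in Theorem A. There is an integer $n_0$ such that $\widehat v(I)\leq v(I^{(n)})/n\leq(1+\ve)\widehat v(I)$ for all $n\geq n_0$, all ideals $I$, and all $v$.
\end{theoremc}

To prove Theorem B, we put all possible elements of all the ideals $\fa_m(\Sigma)$ into one product ring, in the spirit of \cite{vdDS}. They define a single semicontinuous function on the compact space of semivaluations of that ring, and the theorem becomes a minimum principle for this function (Theorem \ref{thm:min}). Over the regular locus we approximate the function using big Cohen--Macaulay algebras, adapting the Jacobian argument of \cite{HH02} and the closure-theoretic approach of \cite{Mu}. Near a singular point we compare it with its norm to a Noether normalization. Normality enters through a connectedness argument like those used for Izumi's theorem \cite{Re,HS}. The local comparisons are joined by Rossi's local maximum principle \cite{Ro}, a step modeled on the work of Forn{\ae}ss and Narasimhan on weakly plurisubharmonic functions \cite{FN}. Two general facts about spaces of semivaluations are proved in an appendix.

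\section{Background}

Here we fix notation for valuations and state the uniformity theorems that we use. Nonpositive powers of an ideal are the unit ideal.

\begin{definition}
For a ring $B$, let $M(B)$ be the set of \emph{semivaluations} $v\colon B\to[0,\infty]$. Thus $v(0)=\infty$, $v(1)=0$, $v(fg)=v(f)+v(g)$, and $v(f+g)\geq\min\{v(f),v(g)\}$. It is a compact Hausdorff space for pointwise convergence. If $B$ is graded, we keep only the \emph{graded} $v$, those with $v(\sum f_e)=\min v(f_e)$. If $B$ is a domain, $\Val(B)\subseteq M(B)$ is the set of $v$ that are finite on nonzero elements. We write $v(\fa)=\inf_{f\in\fa}v(f)$.
\end{definition}

A nonzero proper ideal $I$ of a Noetherian domain has finitely many \emph{Rees valuations}, up to scaling; see \cite[Chapter 10]{SH}. By convention, the zero and unit ideals have none. If $w(\fc)\geq a\,w(I)$ for all Rees valuations $w$ of $I$, where $\fc$ is an ideal and $a>0$, then the same holds for every semivaluation. For an integer $a$, this means $\fc\subseteq\overline{I^a}$. Rees valuations of homogeneous ideals are graded.

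\begin{lemma}\label{lem:isolate}
Let $w$ be a Rees valuation of $I$, let $\fa\neq0$ be an ideal, and let $m\geq1$. There is $g\neq0$ such that
\[
g^m\fa\subseteq\overline{I^{mn}},\qquad\text{where }n=\left\lfloor\frac{w(g)+w(\fa)/m}{w(I)}\right\rfloor.
\]
\end{lemma}
\begin{proof}
No Rees valuation is redundant, so some $g$ has $w(g)/w(I)<w'(g)/w'(I)$ for all the other Rees valuations $w'$. After replacing $g$ by a high power, $(w'(g)+w'(\fa)/m)/w'(I)$ is smallest at $w'=w$.
\end{proof}

\begin{theorem}[{\cite[Theorems 4.12 and 4.13]{Hu}}]\label{thm:huneke}
Let $T$ be a domain essentially of finite type over an excellent local ring, and let $\delta\in T$. There is an integer $c$ such that $\overline{I^{n}}\subseteq I^{n-c}$ and $I^n\cap\delta T\subseteq\delta I^{n-c}$ for all ideals $I$ and all $n$.
\end{theorem}

\begin{corollary}\label{cor:bounded}
If moreover $\delta\neq0$, then $w(\delta)\leq(2c+1)w(I)$ for every ideal $I$ and every Rees valuation $w$ of $I$.
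\end{corollary}
\begin{proof}
Take $g$ and $n$ from Lemma \ref{lem:isolate} with $\fa=(\delta)$ and $m=1$. Then $g\in I^{n-2c}$, so $w(g)\geq w(g)+w(\delta)-(2c+1)w(I)$.
\end{proof}

\begin{theorem}[\cite{HH95,AS,Bh,RS}]\label{thm:bcm}
Every complete local domain has a balanced big Cohen--Macaulay algebra $B$ such that $\overline{J^n}\subseteq J^{n-r+1}B$ for every ideal $J$ with $r$ generators and all $n$.
\end{theorem}

If $B$ is any big Cohen--Macaulay algebra over a complete local domain $T$, then
\begin{equation}\label{eq:solid}
JB\cap T\subseteq\overline J\quad\text{for every ideal }J\subseteq T.
\end{equation}
Indeed, local duality gives a $T$-linear map $\alpha\colon B\to T$ with $\alpha(1)\neq0$, and $f\in JB\cap T$ implies $\alpha(1)f^n\in J^n$ for all $n$.

\begin{theorem}[\cite{IT,DLT}]\label{thm:ca}
Let $Q$ be a complete Noetherian local ring and $\fq$ a prime with $Q_\fq$ regular. There are $n\geq1$ and $\delta\in Q\setminus\fq$ such that $\delta\Ext^n_Q(L,L')=0$ for all finitely generated modules $L$ and $L'$.
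\end{theorem}

\section{Approximation on the Regular Locus}

We begin with a substitute for multiplier ideals. It has the usual defect of a Jacobian factor, but it exists in every characteristic.

\begin{setting}\label{set:T}
$T_0$ is a complete local domain with infinite residue field. The graded ring $T=\bigoplus_{e\geq0}T_e$ is either $T_0$ itself or the Rees algebra of a nonzero ideal of $T_0$. We put $D=\dim T$.
\end{setting}

\begin{proposition}\label{prop:mult}
Work in Setting \ref{set:T}, and let $\fQ$ be a homogeneous prime with $T_\fQ$ regular. There is a homogeneous $\delta\in T\setminus\fQ$ with the following property. Let $\fa\subseteq T_0$ be a nonzero ideal, let $m\geq1$, and let $I_1,\dots,I_r$ be homogeneous ideals. Then the homogeneous ideal
\[
\fj=\{f\in T\mid w(f)\geq w(\fa)/m-D\,w(I_i)\text{ for all $i$ and all Rees valuations $w$ of $I_i$}\}
\]
satisfies $v(\fj)\leq v(\fa)/m+v(\delta)$ for all $v\in\Val(T)$.
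\end{proposition}

We call such a $\delta$ a \emph{multiplier}. Its nonzero homogeneous multiples have the same property. If $T=T_0$ is regular, then $1$ is a multiplier.

\begin{proof}
The completion $\widehat T=\prod_eT_e$ is a complete local domain, regular at the prime $\fQ\widehat T$. Write it as a quotient of a complete regular local ring. By prime avoidance, the kernel contains a regular sequence that generates it locally at this prime. This gives a complete intersection $Q\twoheadrightarrow\widehat T$ of dimension $D$ which is regular at the preimage of $\fQ\widehat T$. Take $\delta_0\in Q$ from Theorem \ref{thm:ca}.

We claim that $\delta_0\Tor_1^Q(L,B)=0$ for every finitely generated $L$ and every balanced big Cohen--Macaulay module $B$. By \cite{AB}, there is an exact sequence $0\to L\to Y\to L'\to0$ with $Y$ of finite projective dimension and $L'$ maximal Cohen--Macaulay. We have $\Tor_1^Q(Y,B)=0$ by the acyclicity criterion \cite[\S9.1]{BH}, so $\Tor_1^Q(L,B)$ is a quotient of $\Tor^Q_2(L',B)$. As $Q$ is Gorenstein, $L'$ is an arbitrarily high syzygy. Hence $\delta_0$ kills $\Ext^1_Q(L',-)$ on finitely generated modules, and multiplication by $\delta_0$ on $L'$ factors through a free module. The claim follows.

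For each pair $(I_i,w)$ take $g$ and $n$ from Lemma \ref{lem:isolate}. Let $\fj'$ be the intersection of the finitely many ideals $(I_i^{n-D+1}:g)$. By the choice of $n$, we have $\fj'\subseteq\fj$.

Fix $a\in\fa$, and let $B$ be the algebra of Theorem \ref{thm:bcm} for the complete local domain $\widehat T[a^{1/m}]$. Each $I_i\widehat T$ has a reduction with $D$ generators, so $ga^{1/m}\in I_i^{n-D+1}B$ for every pair. Thus $a^{1/m}$ lies in the kernel of the map obtained by tensoring the injection
\[
\widehat T/\fj'\widehat T\xrightarrow{\ (g)\ }\bigoplus_{(I_i,w)}\widehat T/I_i^{n-D+1}\widehat T
\]
with $B$ over $Q$. By the claim, $\delta_0a^{1/m}\in\fj'B$. By \eqref{eq:solid}, $\delta_0^ma$ is integral over $\fj^m\widehat T$.

Each $v\in\Val(T)$ extends to $\widehat T$ by $v(\sum f_e)=\inf v(f_e)$. So $v(\fj)\leq v(\fa)/m+v(\delta_0)$. Let $\delta$ be a homogeneous component of the image of $\delta_0$ that lies outside $\fQ$. Then $v(\delta_0)\leq v(\delta)$, as desired.
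\end{proof}

Next we treat many ideals at once. Fix a nonempty set $\Lambda$ and put
\[
T^\sharp=\bigoplus_e T_e^\Lambda=T\otimes_{T_0}T_0^\Lambda .
\]
We write $f_\lambda$ and $\fg_\lambda$ for the images in $T$ of an element $f$ and an ideal $\fg$ under the $\lambda$th projection. A pair $(\lambda,v)\in\Lambda\times\Val(T)$ defines a point $f\mapsto v(f_\lambda)$ of $M(T^\sharp)$. We call these the \emph{coordinate points}.

\begin{lemma}\label{lem:nbhd}
Let $V$ be a neighborhood of $y\in M(T^\sharp)$.
\begin{enumerate}[(a)]
\item There are $\gamma>0$ and a homogeneous $f$ with $y(f)<\infty$ with the following property. For each $\tau>0$ there are a finitely generated homogeneous ideal $\fg$ and a number $0<s<y(\fg)$ such that every $v$ with $v(\fg)\geq s$ satisfies $v(f)\geq y(f)-\tau$, and lies in $V$ if $v(f)<y(f)+\gamma$.
\item $V$ contains a coordinate point.
\end{enumerate}
\end{lemma}
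\begin{proof}
(a) There are homogeneous $f_1,\dots,f_r$ and $\gamma>0$ such that, with $a_i=y(f_i)$, the set $V$ contains every $v$ with $|v(f_i)-a_i|<2\gamma$ for $a_i<\infty$ and $v(f_i)\geq1/\gamma$ for $a_i=\infty$. Let $f$ be the product of the $f_i$ with $a_i<\infty$. We may assume $\tau\leq\gamma$. For each $a_i>0$ choose a rational $0<a_i'<a_i$, with $a_i-a_i'\leq\tau/r$ if $a_i$ is finite and $a_i'\geq1/\gamma$ otherwise. Choose $s>0$ making all $s/a_i'$ integers, and let $\fg$ be generated by the $f_i^{s/a_i'}$.

(b) Suppose not. Take $f,\fg,s$ from (a), and a rational $\rho$ with $y(f)<\rho s\leq y(f)+\gamma$. A Rees valuation $w$ of $\fg_\lambda$, scaled so that $w(\fg_\lambda)=s$, must have $w(f_\lambda)\geq\rho s$. If $\fg_\lambda=0$, the trivial valuation shows that $f_\lambda=0$. So $f_\lambda^n\in\overline{\fg_\lambda^{n\rho}}$ for all $\lambda$ and all divisible $n$. By Theorem \ref{thm:huneke} and homogeneity, $f^n\in\fg^{n\rho-c}$. Letting $n\to\infty$ gives $y(f)\geq\rho s$, a contradiction.
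\end{proof}

\begin{definition}
A \emph{family} on $T_0$ is a function $\vp(\lambda,v)=v(\fa_\lambda)/m_\lambda$ on coordinate points, where the $\fa_\lambda\subseteq T_0$ are nonzero ideals and the $m_\lambda$ are positive integers. Its \emph{regularization} is the lower semicontinuous function
\[
\vp_*\colon M(T^\sharp)\to[0,\infty],\qquad \vp_*(y)=\sup_{V\ni y}\ \inf_{(\lambda,v)\in V}\vp(\lambda,v),
\]
where $V$ runs over the neighborhoods of $y$. A \emph{basic function} on $M(T^\sharp)$ is a finite minimum $\theta(v)=\frac1N\min_i\{v(f_i)+b_i\}$, with $N\geq1$ an integer, $f_i\in T^\sharp$ homogeneous, and $b_i\in\mathbb R$.
\end{definition}

Families are closed under sums and finite minima, and regularization commutes with finite minima. Basic functions are continuous and bounded below. They are closed under sums and positive rational multiples. The essential difference is that the denominators $m_\lambda$ of a family may be unbounded. Below, upper semicontinuous functions take values in $[-\infty,\infty)$.

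\begin{proposition}\label{prop:approx}
Work in Setting \ref{set:T}. Let $\delta$ be a multiplier, and let $\vp,\vp'$ be families.
\begin{enumerate}[(a)]
\item If $y(\delta)<\infty$, then $(\vp+\vp')_*(y)=\vp_*(y)+\vp'_*(y)$.
\item If $h<\vp_*$ is upper semicontinuous and $\eta>0$, then there is a basic function $\theta$ with $h(v)<\theta(v)\leq\vp_*(v)+\eta\,v(\delta)$ for all $v\in M(T^\sharp)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose given positive integers $N,E$ and a finite list of finitely generated homogeneous ideals $\fg\subseteq T^\sharp$. Let $\fj_\lambda$ be the ideal that Proposition \ref{prop:mult} attaches to $\fa_\lambda^N$, $m_\lambda$, and the ideals $\fg_\lambda$. For each $e\leq E$, choose $D$ elements of $(\fj_\lambda)_e$ generating a reduction of $(\fj_\lambda)_eT$. As $\lambda$ varies, they form elements $f_{e,i}\in T^\sharp$. Put
\[
\theta(v)=\tfrac1N\min\bigl\{E,\ \min_{e,i}\,(v(f_{e,i})+e)\bigr\}.
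\]
At a coordinate point this equals $\frac1N\min\{E,(v+\deg)(\fj_\lambda)\}$. By Proposition \ref{prop:mult} and the density of coordinate points,
\begin{equation}\label{eq:upper}
0\leq\theta(v)\leq\vp_*(v)+\tfrac1N\bigl(v(\delta)+\deg\delta\bigr)\quad\text{for all }v\in M(T^\sharp).
\end{equation}

\begin{Claim*}
Let $\vp^1,\dots,\vp^r$ be families, and let $b<(\sum\vp^j)_*(y)$. There are an ideal $\fg$ and an open set $V'\ni y$ such that the corresponding functions $\theta^j$ satisfy $\sum\theta^j\geq b$ on $V'$, provided that $\fg$ is on the list, $N\gg0$, and $E\geq Nb$.
\end{Claim*}

We may assume $b>0$. Choose $b<b'<b''$ and a neighborhood $V$ of $y$ with $\sum\vp^j>b''$ at the coordinate points of $V$. Take $f,\gamma$ from Lemma \ref{lem:nbhd}, an integer $\beta\geq b'/\gamma$, and $\tau>0$ with $2\beta\tau<b'-b$. Then take $\fg,s$ from that lemma, and let
\[
V'=\{v\mid v(\fg)>s,\ v(f)<y(f)+\tau\}.
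\]
Assume $rDs/N<b''-b'$. Let $(\lambda,v)\in V'$, and put $\fc=\prod_j\fj^j_\lambda$. By density it suffices to show that $v(\fc)/N\geq b$.

The ideal $\fg_\lambda$ is proper. It is nonzero, for otherwise the trivial valuation would give a coordinate point of $V$ with $\sum\vp^j=0$. Let $w$ be a Rees valuation of $\fg_\lambda$ with $w(\fg_\lambda)=s$. If $(\lambda,w)\in V$, then $w(\fc)/N\geq b'$ by the definition of the $\fj_\lambda^j$. If not, then $w(f_\lambda)\geq y(f)+\gamma$. In both cases
\[
w(\fc)/N+\beta\,w(f_\lambda)\geq b'+\beta(y(f)-\tau).
\]
The left side is $w(\fc f_\lambda^{\beta N})/N$, and $v(\fg_\lambda)\geq s$. So the same inequality holds for $v$. Thus $v(\fc)/N\geq b'-2\beta\tau>b$, which proves the claim.

In (a), the inequality $\geq$ is clear. The reverse follows from the claim with $r=2$ and from \eqref{eq:upper}, on letting $N\to\infty$.

For (b), compactness gives $\eta_0>0$ with $h+\eta_0<\vp_*$. At each point $y$, apply the claim with $r=1$ and $h(y)+\eta_0<b<\vp_*(y)$, and shrink $V'$ so that $h+\eta_0<b$ on it. Finitely many such sets cover $M(T^\sharp)$. Put their ideals on the list. Then $\theta-\eta_0$ has the required properties for $E\gg N\gg0$.
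\end{proof}

Now let $T$ be a Rees algebra and $X=\Proj T$. Put $M(X)=\{v\in M(T^\sharp)\mid v(T_1)=0\}$. This is a Berkovich space: a point of it is a point of $X\times_{T_0}\Spec T_0^\sharp$, together with a real valuation of its residue field that is nonnegative on $T_0^\sharp$. So $M(X)$ depends only on $X$, functorially. The \emph{support} of a point of $M(X)$ is its image in the scheme $X$. We call the point \emph{regular} if $X$ is regular there.

The map $(y,L)\mapsto y+L\deg$ identifies $M(X)\times[0,\infty)$ with the open subset $\{v(T_1)<\infty\}$ of $M(T^\sharp)$. The coordinate points become $(\Lambda\times\Val(T_0))\times[0,\infty)$. Hence $\vp_*(y+L\deg)$ is independent of $L$, and it is the lower limit of $\vp$ at $y$ computed in $M(X)$. We denote it by $\vp_X(y)$. By compactness, for $x\in M(T_0^\sharp)$,
\begin{equation}\label{eq:fiber}
\vp_*(x)=\min\{\vp_X(y)\mid y\in M(X)\text{ lies over }x\}.
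\end{equation}
The same formula holds for any continuous map between such compact spaces that carries coordinate points onto coordinate points and preserves $\vp$.

\begin{proposition}\label{prop:liouville}
Let $x\in M(T_0^\sharp)$. Let $U\subseteq X$ be a regular open subscheme whose fiber over the support of $x$ is geometrically connected. Then $\vp_X$ is constant on the points over $x$ with support in $U$.
\end{proposition}
\begin{proof}
Let $y,y'$ be two such points. There is an algebraically closed field $\kappa$, complete for a nontrivial valuation $\val$, and a map $T_0^\sharp\to\kappa$ inducing $x$, such that $y$ and $y'$ come from $\kappa$-points of $U_\kappa$. By connectedness we may assume that these lie on one irreducible component. By symmetry it suffices to prove $\vp_X(y)\geq\vp_X(y')$.

Lift $y\neq y'$ to the affine cone $\Spec(T\otimes_{T_0}\kappa)$, with coordinates of minimal valuation $0$. Any $\kappa$-point of the cone with integral coordinates defines a point of $M(T^\sharp)$, by applying $\val$ to homogeneous elements, and it does so continuously. Fix $b<\vp_X(y')$. Choose a compact neighborhood $\Gamma$ of $y'$ in $M(T^\sharp)$ on which $\vp_*>b$, and a ball $\Omega$ around $y'$ in the cone that maps into $\Gamma$. We claim that there is $L\geq0$ such that every homogeneous polynomial $f$ over $\kappa$ satisfies
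\begin{equation}\label{eq:BW}
\val f(y)+L\deg f\geq\inf_\Omega\val f.
\end{equation}

To see this, join $y$ and $y'$ by an irreducible curve in the cone, and pass to its smooth projective model. Let $H$ be an effective divisor at infinity bounding the poles of the coordinates. By Riemann--Roch there is a nonconstant function $s$ that has poles only at $y'$, vanishes along $H$, and has $s(y)\neq0$. For large $\rho\in|\kappa^\times|$, we have $|s(y)|\leq\rho$ and $\{|s|=\rho\}$ maps into $\Omega$. The function $fs^{\deg f}$ is integral over $\kappa[s]$, so its maximum modulus on $\{|s|\leq\rho\}$ is attained on $\{|s|=\rho\}$. This gives \eqref{eq:BW}.

Apply Proposition \ref{prop:approx}(b) with $h=b$ on $\Gamma$ and $h=-\infty$ elsewhere, using a multiplier with $y(\delta)<\infty$. By \eqref{eq:BW},
\[
b\leq\theta(y+L\deg)\leq\vp_X(y)+\eta\,(y(\delta)+L\deg\delta).
\]
Since $L$ does not depend on $\eta$, we conclude that $b\leq\vp_X(y)$.
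\end{proof}

\section{The main valuative problem}

In this section we remove the multiplier $\delta$.

\begin{setting}\label{set:S}
$A$ is a complete regular local ring with infinite residue field. $S$ is its normalization in a finite normal extension of $\Frac A$, and $G$ is the automorphism group of that extension. We write $M=M(S^\sharp)$. For a prime $\fq\subseteq S$, we put $Z(\fq)=\{x\in M\mid x(\fq)=\infty\}$.
\end{setting}

\begin{definition}
A lower semicontinuous function $u$ on a compact set $\Gamma\subseteq M$ is \emph{approximable} if, for every upper semicontinuous $h<u$, there is a basic function $\theta$ with $h<\theta\leq u$ on $\Gamma$. The \emph{hull} of a nonempty set $K\subseteq M$ is the compact set
\[
\widehat K=\{x\in M\mid x(f)\geq\inf_{v\in K}v(f)\text{ for all }f\in S^\sharp\}.
\]
\end{definition}

Adding a basic function preserves approximability. Our aim is to show that $\vp_*$ has the same minimum on $\widehat K$ as on $K$, for every compact $K$.

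\begin{lemma}\label{lem:galois}
Work in Setting \ref{set:S}.
\begin{enumerate}[(a)]
\item The fibers of $M\to M(A^\sharp)$ are the $G$-orbits.
\item For each $x\in M$ there is $b\in S^\sharp$, with all $b_\lambda\neq0$, such that $x(b)$ is finite and $x(b)<x'(b)$ for every conjugate $x'\neq x$.
\item A $G$-invariant family $\psi$ on $S$ comes from a family on $A$. The function $\psi_*$ is the pullback of its regularization on $M(A^\sharp)$, and is approximable on $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the completed residue field of the restriction of $x$ to $A^\sharp$. As $S^\sharp=S\otimes_AA^\sharp$, the fiber through $x$ is $\Spec(S\otimes_A\mathcal H)$. The group $G$ is transitive on the geometric fibers of $\Spec S\to\Spec A$, which gives (a).

For (b), approximate the idempotent of $S\otimes_A\mathcal H$ belonging to $x$, and clear denominators. The idempotent of $A^\sharp$ supported on $\{\lambda\mid b_\lambda=0\}$ kills $b$, so it has value $\infty$ at $x$ and at its conjugates. We may therefore add it to $b$.

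For (c), let $\fa=(a_i)\subseteq S$. Let $\fc\subseteq A$ be generated by the coefficients of $\Norm(\sum a_iu_i)$, where the $u_i$ are variables. By Gauss's lemma,
\begin{equation}\label{eq:norm}
v(\fc)=q\sum_{\sigma\in G}v(\sigma\fa)\qquad\text{for all }v\in\Val(S),
\end{equation}
where $q$ is the inseparable degree. So $\psi$ comes from $A$. The second assertion follows from (a) and \eqref{eq:fiber}. The third is Proposition \ref{prop:approx}(b) for $A$, with $\delta=1$.
\end{proof}

The next lemma says that $\vp_*$ can be computed at regular points of a blowup. It is here that normality is essential.

\begin{lemma}\label{lem:blowup}
Let $\fq\subseteq S$ be prime. There are an element $g\in S\setminus\fq$ and a blowup $X\to\Spec S$, whose regular locus meets the fiber over $\fq$, with the following property. If $x\in Z(\fq)$ and $x(g)<\infty$, then $\vp_X(y)=\vp_*(x)$ for every family $\vp$ and every regular point $y$ over $x$.
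\end{lemma}
\begin{proof}
Let $c$ be the height of $\fq$. If $c\leq1$, take $X=\Spec S$. Otherwise let $\fn=\fq\cap A$, let $X_A$ be the blowup of $\fn$, and let $X$ be the normalized blowup of $\fn S$. The group $G$ acts on $X$, and $X\to X_A$ is finite. The fiber $X_\fq$ has pure dimension $c-1$. Its generic points have codimension one in $X$, so they are regular points of $X$.

The geometric fiber over $\fq$ cannot be disconnected by removing a closed set of dimension less than $c-2$. To see this, replace $S_\fq$ by the completion of its strict henselization, which is a normal domain. The normalized extended Rees algebra of $\fn$ is then excellent and normal of dimension $c+1$. So it is analytically irreducible at its homogeneous maximal ideal. The cone over the fiber is cut out in it by one equation, and Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA} applies.

The scheme $X$ has finitely many singular points of codimension two. By \cite{Li}, there is a blowup $X'\to X$ that resolves them and is an isomorphism over the regular locus. Let $U\subseteq X$ be the largest open set over which $X'$ is regular, and let $U'$ be its preimage. Then $U$ contains all points of codimension at most two, so $U_\fq$ is geometrically connected. By Zariski's connectedness theorem, so is $U'_\fq$. By \cite[9.7.7]{EGA} and excellence, there is $g\notin\fq$ such that, for every prime $\fq'\supseteq\fq$ with $g\notin\fq'$, the fiber $U'_{\fq'}$ is geometrically connected and $A/\fn$ is regular at $\fq'\cap A$. Let $x$ be as in the statement. We make two observations.
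\begin{enumerate}[(i)]
\item \emph{$\vp_X$ is constant on the regular points over $x$.} Indeed, $M(X')\to M(X)$ is a homeomorphism over the open set of regular points, and Proposition \ref{prop:liouville} applies to $U'$.
\item \emph{If $\psi$ is $G$-invariant, then $\psi_X=\psi_*(x)$ at all points over $x$.} Indeed, the relevant fiber of $X_A$ is a projective space along which $X_A$ is regular. By Proposition \ref{prop:liouville}, $\psi_{X_A}$ is constant on the fiber of $M(X_A)$, and by \eqref{eq:fiber} and Lemma \ref{lem:galois}(c) the constant is $\psi_*(x)$. Over regular points the fibers of $M(X)\to M(X_A)$ are $G$-orbits, as in Lemma \ref{lem:galois}(a). So $\psi_X$ is the pullback of $\psi_{X_A}$ there.
\end{enumerate}

Now let $y$ be a regular point over $x$. We have $\vp_X(y)\geq\vp_*(x)$ by \eqref{eq:fiber}, so assume $\vp_*(x)<\infty$. Take $b$ from Lemma \ref{lem:galois}(b). Adding $n\,v(b)$ to $\vp$ changes both sides by $n\,x(b)$. Taking $n$ large, we may assume that $\vp_*(x')>\vp_*(x)$ for every conjugate $x'\neq x$. By (ii) applied to $\psi=\min_\sigma\vp\circ\sigma$,
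\[
\min_{\sigma\in G}\vp_X(\sigma y)=\min_{\sigma\in G}\vp_*(\sigma x)=\vp_*(x).
\]
If $\sigma x\neq x$, then $\vp_X(\sigma y)\geq\vp_*(\sigma x)>\vp_*(x)$. So the minimum on the left is attained at some $\sigma$ fixing $x$. By (i), it equals $\vp_X(y)$.
\end{proof}

We draw two consequences. The first concerns a neighborhood of a point, and the second a stratum.

\begin{proposition}\label{prop:local}
Let $\vp$ be a family, let $x\in M$ satisfy $\vp_*(x)<1$, and let $\eta>0$. There is an approximable function $\Psi$ on $M$, bounded below, such that $\Psi(x)\leq\vp_*(x)+\eta$ and $\Psi\geq\min\{\vp_*,1\}$ near $x$.
\end{proposition}
\begin{proof}
Regularization is additive at $x$. This follows from Lemma \ref{lem:blowup}, applied to the support of $x$, and Proposition \ref{prop:approx}(a).

For each conjugate $x'\neq x$, Lemma \ref{lem:galois}(b) gives an element that is finite at $x'$ and positive at $x$. High powers of these generate an ideal $\fg$ with $x(\fg)>1$. Put $\vp'=\min\{\vp,v(\fg)\}$. Then $\vp'_*$ is finite on the orbit of $x$, equals $\vp_*$ at $x$, and is at least $\min\{\vp_*,1\}$ near $x$. Define
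\[
\Psi=\Bigl(\sum_{\sigma\in G}\vp'\circ\sigma\Bigr)_*-\sum_{\sigma\neq1}\vp'_*(\sigma x)+\eta.
\]
This is approximable by Lemma \ref{lem:galois}(c). By additivity, $\Psi(x)=\vp_*(x)+\eta$. For $v$ near $x$, lower semicontinuity gives $\sum_{\sigma\neq1}\vp'_*(\sigma v)\geq\sum_{\sigma\neq1}\vp'_*(\sigma x)-\eta$. Hence $\Psi(v)\geq\vp'_*(v)$.
\end{proof}

\begin{proposition}\label{prop:strata}
For each prime $\fq\subseteq S$ there is $g\in S\setminus\fq$ such that $v\mapsto\vp_*(v)+\alpha\,v(g)$ is approximable on $Z(\fq)$, for every family $\vp$ and every rational $\alpha>0$.
\end{proposition}
\begin{proof}
Take $X=\Proj T$ and $g$ from Lemma \ref{lem:blowup}. Choose a closed point $\xi$ of $X_\fq$ at which $X$ is regular. Choose a multiplier $\delta$ of positive degree such that $\xi\in\{\delta\neq0\}$ and this open subset of $X$ is regular. The residue field of $\xi$ has finite degree $r$ over $\Frac(S/\fq)$. Let $O$ be the integral closure of $S/\fq$ in it. Clearing denominators in the coordinates of $\xi$ gives an $S$-algebra map $\chi\colon T\to O$ with $\chi(\delta)\neq0$. Replace $g$ by a multiple outside $\fq$ so that $g\in\chi(\delta)O$, the module $O[1/g]$ is free over $(S/\fq)[1/g]$, and $g$ lies in the conductor of $S/\fq$.

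Let $x\in Z(\fq)$ with $x(g)<\infty$ be induced by $S^\sharp\to\kappa$, with $\kappa$ algebraically closed. Count the points of $\Spec(O\otimes_S\kappa)$ with multiplicity. Through $\chi$ they give points $y_1,\dots,y_r\in M(T^\sharp)$ over $x$ with $y_j(\delta)\leq x(g)$. By Lemma \ref{lem:blowup}, $\vp_*(y_j)=\vp_*(x)$.

Let $h<\vp_*+\alpha\,v(g)$ be upper semicontinuous on $Z(\fq)$. By compactness, $h<\vp_*+\alpha'v(g)$ for some rational $0<\alpha'<\alpha$. Pull $h-\alpha'v(g)$ back to $M(T^\sharp)$ and extend it by $-\infty$. Apply Proposition \ref{prop:approx}(b) to this function, with $\eta=\alpha-\alpha'$. We obtain $\theta=\frac1N\min_i\{v(f_i)+b_i\}$ such that, for all $x$ as above,
\begin{equation}\label{eq:average}
h(x)<\frac1r\sum_j\theta(y_j)+\alpha'x(g)\leq\vp_*(x)+\alpha\,x(g).
\end{equation}
Raising the $f_i$ to a power, we may assume $1/(rN)<\alpha'$.

Taking norms for each $\lambda$, write $g\cdot\Norm(\sum_i\chi(f_i)u_i)=\sum_\mu c_\mu u^\mu$, with $c_\mu\in S^\sharp$ defined modulo $\fq$. In a basis of $O[1/g]$ the norm is a fixed polynomial with bounded denominators, so it commutes with specialization to $\kappa$. By Gauss's lemma, the middle term of \eqref{eq:average} equals
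\[
\frac1{rN}\min_\mu\Bigl\{x(c_\mu)+\sum_i\mu_ib_i\Bigr\}+\Bigl(\alpha'-\frac1{rN}\Bigr)x(g).
\]
This is a basic function of $x$. It is infinite where $x(g)=\infty$, so it satisfies the required inequalities on all of $Z(\fq)$.
\end{proof}

We also need two analogues of classical facts about uniform algebras: the existence of peak points and Rossi's principle. They hold for any ring, and we prove them in the appendix.

\begin{proposition}\label{prop:rossi}\leavevmode
\begin{enumerate}[(a)]
\item Let $u$ be approximable on a compact set $\Gamma$, with finite minimum. The minimum is attained at a point $x$ with the following property. For every open $V\ni x$ and all $\eta,L>0$, there is a basic $\theta$ with $\theta\geq0$ on $\Gamma$, $\theta(x)\leq\eta$, and $\theta\geq L$ on $\Gamma\setminus V$.
\item Let $U$ be open in $\widehat K$ and disjoint from $K$, and let $x\in U$. There is no $f\in S^\sharp$ such that $x(f)$ is finite and $x(f)<v(f)$ for all $v$ in the boundary $\partial U$ of $U$ in $\widehat K$.
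\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:min}
Work in Setting \ref{set:S}. Let $\vp$ be a family and $K\subseteq M$ a nonempty compact set. If $\vp_*\geq1$ on $K$, then $\vp_*\geq1$ on $\widehat K$.
\end{theorem}
\begin{proof}
Call $x\in\widehat K$ \emph{bad} if $\vp_*(x)<1$, and suppose that bad points exist. Let $\mathfrak i\subseteq S$ be the intersection of their supports, and let $\fq$ be a minimal prime of $\mathfrak i$. Take $g$ from Proposition \ref{prop:strata}. Multiply it by an element outside $\fq$ that lies in all other minimal primes of $\mathfrak i$. Then some bad point has $x(g)<\infty$. Every such point lies in $Z(\fq)$, since $g\fq\subseteq\mathfrak i$.

For small rational $\alpha>0$, the approximable function $\vp_*+\alpha\,v(g)$ has minimum $\mu<1$ on $\Gamma=\widehat K\cap Z(\fq)$. Let $x$ be the point given by Proposition \ref{prop:rossi}(a). Then $\vp_*(x)\leq\mu$ and $x(g)<\infty$. In particular $x\notin K$. Fix $0<\eta<(1-\mu)/4$, and take $\Psi$ from Proposition \ref{prop:local}. Choose an open $V\ni x$ whose closure misses $K$, with $v(g)<\infty$ and $\Psi\geq\min\{\vp_*,1\}$ on $\overline V$. Then
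\begin{equation}\label{eq:off}
\Psi\geq1\quad\text{on }(\widehat K\cap\overline V)\setminus Z(\fq).
\end{equation}

Choose $L>0$ with $\Psi\geq1-L$ on $M$, and take $\theta$ from Proposition \ref{prop:rossi}(a). By compactness there is $s<\infty$ such that every $v\in\widehat K$ with $v(\fq)\geq s$ has $\theta(v)\geq-\eta$, and has $\theta(v)\geq L-\eta$ if $v\notin V$. Put
\[
U=\{v\in\widehat K\cap V\mid v(\fq)>s\}.
\]
This contains $x$ and misses $K$. A point $v\in\partial U$ has $v(\fq)\geq s$, and either $v\notin V$ or $v(\fq)=s$. In the second case \eqref{eq:off} applies. In both cases $(\Psi+\theta)(v)\geq1-\eta$. On the other hand, $(\Psi+\theta)(x)\leq\mu+2\eta<1-2\eta$.

Since $\Psi+\theta$ is approximable, some basic $\theta'\leq\Psi+\theta$ exceeds $1-2\eta$ on $\partial U$. Let $v(f)+b$ be a term of $\theta'$ that attains the minimum at $x$. Then $x(f)$ is finite, and $x(f)<v(f)$ for all $v\in\partial U$. This contradicts Proposition \ref{prop:rossi}(b).
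\end{proof}

\section{Main results}

\begin{theorem}\label{thm:valuation}
Let $R$ be an excellent normal local domain and $\ve>0$. There is a constant $C$ such that, for every admissible set $\Sigma$ and all positive integers $n_1,\dots,n_k$,
\[
\fa_m(\Sigma)\subseteq\fa_{n_1}(\Sigma)\cdots\fa_{n_k}(\Sigma)\quad\text{whenever}\quad m\geq(1+\ve)(n_1+\dots+n_k)+Ck.
\]
\end{theorem}
\begin{proof}
We may assume that $R$ is not a field, and we need only consider nonempty $\Sigma$.

\smallskip\noindent\textbf{Reduction to complete rings.}
Let $R'$ be the completion of $R[u]_{\fm R[u]}$. The map $R\to R'$ is regular and faithfully flat, so $R'$ is a normal domain and normalized blowups commute with this base change. The prime divisor of $w\in\Sigma$ on the normalized blowup of $I_w$ pulls back to a reduced divisor. Its components give Rees valuations of $I_wR'$ extending $w$. These form an admissible set $\Sigma'$, and flat base change gives $\fa_n(\Sigma)R'=\fa_n(\Sigma')$. So we may assume that $R$ is complete with infinite residue field.

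\smallskip\noindent\textbf{Reduction to an inequality.}
It suffices to find $N\geq1$ such that
\begin{equation}\label{eq:goal}
\frac{v(\fa_N(\Sigma))}N\leq(1+\ve)\frac{v(\fa_m(\Sigma))}m\quad\text{for all $\Sigma$, all $m\geq1$, and all $v\in\Val(R)$.}
\end{equation}
Indeed, with $c$ from Theorem \ref{thm:huneke}, this gives $\fa_m\subseteq\overline{\fa_N^{\,j+c}}\subseteq\fa_N^{\,j}$ for $m\geq(1+\ve)N(j+c)$. For $j=\sum\lceil n_i/N\rceil$ we have $\fa_N^{\,j}\subseteq\fa_{n_1}\cdots\fa_{n_k}$. So $C=(1+\ve)N(c+1)$ works.

\smallskip\noindent\textbf{Reduction to Setting \ref{set:S}.}
By Cohen's theorem, $R$ is finite over a complete regular local ring $A$. Let $S$ be the normalization of $A$ in a normal closure of $\Frac R$, and let $e=[\Frac S:\Frac R]$. The extensions to $S$ of the valuations in $\Sigma$ form an admissible set $\Sigma'$. The ideal $\fa_N(\Sigma')$ is stable under the automorphisms of $S$ over $R$. Taking norms as in \eqref{eq:norm}, we get an ideal $\fc\subseteq R$ with $v(\fc)=e\,v(\fa_N(\Sigma'))$ for all $v\in\Val(S)$. Then $\fc\subseteq\fa_{eN}(\Sigma)$, and $\fa_m(\Sigma)\subseteq\fa_m(\Sigma')$. So \eqref{eq:goal} for $S$ and $N$ implies \eqref{eq:goal} for $R$ and $eN$. We may thus assume $R=S$.

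\smallskip\noindent\textbf{The universal family.}
Let $\Lambda$ be the set of all triples $\lambda=(\Sigma,m,f)$, with $\Sigma$ admissible, $m\geq1$, and $0\neq f\in\fa_m(\Sigma)$. Put $\vp(\lambda,v)=v(f)/m$. Let $K\subseteq M$ be the closure of the set of coordinate points $(\lambda,w)$ with $w\in\Sigma$.

We check that $\vp_*\geq1$ on $K$. Let $\delta\neq0$ be a multiplier for $S$, and fix $n\geq1$. For each $\lambda$, apply Proposition \ref{prop:mult} to $(f^n)$, $m$, and the ideals $I_w$. Replace the resulting ideal by a reduction with $D=\dim S$ generators. As $\lambda$ varies, we get a finitely generated ideal $\fj\subseteq S^\sharp$ with
\[
n-D\leq x(\fj)\leq n\,\vp_*(x)+x(\delta)\quad\text{for all }x\in K.
\]
By Corollary \ref{cor:bounded}, $x(\delta)$ is bounded on $K$. Letting $n\to\infty$ gives $\vp_*\geq1$ on $K$.

By Theorem \ref{thm:min}, the compact set $F=\{x\in M\mid\vp_*(x)\leq1/(1+\ve)\}$ misses $\widehat K$. So each $x\in F$ has some $b\in S^\sharp$ with $x(b)<\inf_Kv(b)$. After replacing $b$ by a power, a positive integer lies strictly between these two values. Pass to a finite subcover of $F$ and take further powers. We get $b_1,\dots,b_r\in S^\sharp$ and one integer $N$ such that $\min_ix(b_i)<N$ on $F$, and $\min_ix(b_i)\geq N$ on $K$.

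The second condition says that $(b_i)_\lambda\in\fa_N(\Sigma)$ for every $\lambda=(\Sigma,m,f)$. We have $\vp_*\leq\vp$ at coordinate points. So the first condition gives, for all $v\in\Val(S)$,
\[
(1+\ve)\,v(f)/m\leq1\quad\Longrightarrow\quad v(\fa_N(\Sigma))<N.
\]
Applying this to all positive multiples of $v$ yields \eqref{eq:goal}.
\end{proof}

For symbolic powers it is convenient to allow any multiplicative set $W$. We write $I_W^{(n)}$ for the contraction of $I^nR_W$ to $R$. This covers the definitions by associated primes and by minimal primes.

\begin{theorem}\label{thm:symbolic}
Let $R$ be a normal domain essentially of finite type over an excellent local ring, and let $\ve>0$. There is a constant $C$ such that, for all ideals $I$, all multiplicative sets $W$, and all positive integers $n_1,\dots,n_k$,
\[
I_W^{(m)}\subseteq I_W^{(n_1)}\cdots I_W^{(n_k)}\quad\text{whenever}\quad m\geq(1+\ve)(n_1+\dots+n_k)+Ck.
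\]
\end{theorem}
\begin{proof}
First let $R$ be local. We may assume that $I\neq0$ and $I\cap W=\varnothing$. Let $\Sigma$ be the set of Rees valuations of $I$ whose centers miss $W$, scaled so that $w(I)=1$. Then $\fa_n(\Sigma)=\overline{I^n}R_W\cap R$. By Theorem \ref{thm:huneke},
\[
I_W^{(n)}\subseteq\fa_n(\Sigma)\quad\text{and}\quad\fa_{n+c}(\Sigma)\subseteq I_W^{(n)}.
\]
Apply Theorem \ref{thm:valuation} to the integers $n_i+c$, and increase $C$ by $(1+\ve)c$.

The conclusion passes to localizations and to finite products. It also descends along faithfully flat maps, because $I_W^{(n)}$ commutes with flat base change. In general, $R$ is a localization of a normal domain of finite type over an excellent local domain $R_0$. So we may assume $R=R_0[r_1,\dots,r_l]$, with $R_0\subseteq R$. Let $P\subseteq R[z]$ be the normalization of $R_0[z,r_1z,\dots,r_lz]$. This graded ring has finitely many homogeneous maximal ideals $\mathfrak M_i$, and $P[1/z]=R[z^{\pm1}]$. Each prime $\fp$ of $R$ gives a homogeneous prime $\fp R[z^{\pm1}]\cap P$, which lies in some $\mathfrak M_i$. Hence $R\to\prod_iP_{\mathfrak M_i}[1/z]$ is faithfully flat, and we are done by the local case.
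\end{proof}

\begin{corollary}\label{cor:wald}
In the situation of Theorem \ref{thm:symbolic}, we have
\[
n\,\widehat v(I)\leq v(I^{(n)})\leq\bigl((1+\ve)n+C\bigr)\,\widehat v(I)
\]
for all $I$, all $n\geq1$, and all $v\in M(R)$. In particular, Theorem C holds.
\end{corollary}
\begin{proof}
The first inequality holds because $n\mapsto v(I^{(n)})$ is subadditive. For the second, take $m=\lceil k((1+\ve)n+C)\rceil$. Then $v(I^{(m)})\geq k\,v(I^{(n)})$. Divide by $m$ and let $k\to\infty$. Theorem C follows by using $\ve/2$ in place of $\ve$.
\end{proof}

\begin{example}\label{ex:An}
Let $R=\mathbb C[x,y,z]/(xy-z^a)$ with $a\geq2$, and let $\fp=(x,z)$. Then $x^j\in\fp^{(aj)}\setminus\fp^{j+1}$. So any $h$ with $\fp^{(hk)}\subseteq\fp^k$ for all $k$ is at least $a$. For the same reason, the constant in Theorem \ref{thm:symbolic} satisfies $C\geq a-1-\ve$. Thus $C$ cannot be bounded in terms of $\ve$, the dimension, and the multiplicity, although the leading coefficient is the same for all $a$.
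\end{example}

\appendix
\section{Proof of Proposition \ref{prop:rossi}}

Both arguments are adapted from the theory of complex uniform algebras; see \cite{Ro} for the second.

\begin{proof}[Proof of (a)]
Call a nonempty closed set $F\subseteq\Gamma$ \emph{exposed} if, for every open $V\supseteq F$ and every $\eta>0$, there is a basic $\theta$ with $\theta\geq0$ on $\Gamma$, $\theta\leq\eta$ on $F$, and $\theta\geq1$ on $\Gamma\setminus V$. By scaling, we may replace $1$ by any $L$. The set $\Gamma$ is exposed. By compactness, so is the intersection of a chain of exposed sets.

Let $F$ be exposed, and let $u$ be approximable with finite minimum $\mu$ on $F$. We claim that $F'=\{v\in F\mid u(v)=\mu\}$ is exposed. Given an open $V\supseteq F'$ and $\eta>0$, choose a rational $\gamma>0$ with $u>\mu+\gamma$ on $F\setminus V$. There is a basic $\theta_0\leq u$ with $\theta_0>\mu-\eta\gamma$ on $F$ and $\theta_0>\mu+\gamma$ on $F\setminus V$. Put $\theta_1=(\theta_0-\mu)/\gamma+\eta$. Then $\theta_1\leq\eta$ on $F'$, and
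\[
V_1=\{\theta_1>0\}\cap(V\cup\{\theta_1>1\})
\]
is a neighborhood of $F$. Choose $L>0$ with $\theta_1\geq1-L$. As $F$ is exposed, there is a basic $\theta_2\geq0$ on $\Gamma$ with $\theta_2\leq\eta$ on $F$ and $\theta_2\geq L$ on $\Gamma\setminus V_1$. Then $\theta_1+\theta_2$ is nonnegative on $\Gamma$, at most $2\eta$ on $F'$, and at least $1$ on $\Gamma\setminus V$. This proves the claim.

So the set where $u$ attains its minimum on $\Gamma$ is exposed. By Zorn's lemma it contains a minimal exposed set. By the claim, each function $v\mapsto v(f)$ is constant on that set, which is therefore a point.
\end{proof}

\begin{proof}[Proof of (b)]
Suppose that such an $f$ exists. Extend each $v\in M$ to $S^\sharp[t^{\pm1}]$ by $v(\sum f_it^i)=\min_i\{v(f_i)+i\}$, and put $\nu=\inf_{v\in K}v$. Let $\mathcal B$ be the separated completion of $S^\sharp[t^{\pm1}]$ for the seminorm $e^{-\nu}$. This is a Banach ring with a topologically nilpotent unit. The points of its Berkovich spectrum have value $1$ on $t$ and restrict to points of $\widehat K$. Conversely, the extension of each point of $\widehat K$ lies in this spectrum.

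Replace $f$ by a suitable $f^nt^{-a}$, so that $x(f)<0<v(f)$ for all $v\in\partial U$. The rational localization $\mathcal B\langle1/f\rangle$ has spectrum $\{v\mid v(f)\leq0\}$. The points that restrict into $U$ form an open and closed subset of it. By the Shilov idempotent theorem (\cite[Theorem 7.4.1]{Be}, \cite[Proposition 2.6.4]{KL}), there is an idempotent $e\in\mathcal B\langle1/f\rangle$ equal to $1$ on this subset and to $0$ on its complement. Write $e=\sum_{j\geq0}b_jf^{-j}$, with $b_j\in\mathcal B$ and $\nu(b_j)\to\infty$. Choose a real $c\leq\inf_j\nu(b_j)$, and put
\[
g_n=\sum_{j\leq n}b_jf^{n-j}\in\mathcal B,\qquad\text{so that}\qquad g_n=f^ne-\sum_{j>n}b_jf^{n-j}\ \text{ in }\mathcal B\langle1/f\rangle.
\]

Let $v\in K$. If $v(f)\geq0$, the first expression gives $v(g_n)\geq c$. If $v(f)<0$, then $e$ vanishes at $v$, and the second expression gives $v(g_n)\geq c$. Hence $\nu(g_n)\geq c$, and so $x(g_n)\geq c$. But $e=1$ at $x$, so $x(g_n)=n\,x(f)<c$ for large $n$. This is a contradiction.
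\end{proof}

\end{document}
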